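\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}
\title{Closing of diagonal orbits and non-equidistribution in compact quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the compact orbits of a maximal split torus on a compact quotient of a split simple Lie group of higher rank. Our results concern lattices of inner type, which include the lattices in $\SL_n(\bR)$ attached to division algebras over $\bQ$. We show that every piece of radius $R$ of every orbit is shadowed by a compact orbit of diameter $O(R)$, and that this rate is optimal. It follows that compact orbits need not equidistribute even though there is no cusp. In fact, any countable family of ergodic measures appears, with positive weights, in a single limit of periodic measures. The orbits are obtained from explicit units in deep congruence subgroups, which we move into position with Hecke operators.
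\end{abstract}
\maketitle

\section{Introduction}
This paper is about sequences of compact orbits of the diagonal group on spaces which have no cusp. The example to keep in mind is the following. Let $D$ be a central division algebra of degree $n\ge3$ over $\bQ$ with $D\otimes\bR\simeq M_n(\bR)$, and let $\Gamma$ be the group of elements of reduced norm one in an order of $D$. Then
\[
X_D=\SL_n(\bR)/\Gamma
\]
is compact, and the group $A$ of positive diagonal matrices acts on it. We consider two questions about the compact $A$-orbits.

\subsection{Equidistribution}
A compact orbit $Ay$ carries a unique $A$-invariant probability measure $\mu_{Ay}$, and we call such measures \emph{periodic}. In rank one the periodic measures are dense among the invariant ones. In higher rank invariant measures are expected to be scarce, and one might hope that periodic measures equidistribute.

Two obstructions to this are well known. The orbits may stay inside a closed orbit of an intermediate group, and they may lose mass to a cusp. When $n$ is prime neither obstruction exists on $X_D$ (see \cite{ELMV1}), which makes this space the natural test case.

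\begin{problem}\label{prob:equi}
Let $n\ge3$ be prime and let $Ay_k$ be distinct compact orbits in $X_D$. Must $\mu_{Ay_k}$ converge to the Haar measure? Must every limit at least be ergodic?
\end{problem}

As far as we know both questions were open for every $D$. We show that for every $D$ the answer to both is negative.

\subsection{Closing of orbits}
The second question asks how large a compact orbit has to be in order to follow a given piece of an arbitrary orbit. We state it in the generality in which we shall work.

Let $G$ be the group of real points of a simply connected, almost simple, split real algebraic group of rank $r\ge2$. Let $A$ be the identity component of a maximal split torus, let $\fa$ be its Lie algebra, and write $a(v)=\exp v$ for $v\in\fa$. Let $\Gamma<G$ be a cocompact lattice and put $X=G/\Gamma$. A right invariant Riemannian metric on $G$ gives a metric $d$ on $X$ and a Euclidean norm on $\fa$.

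An orbit $Ay$ is compact exactly when its group of periods $\{v\in\fa:a(v)y=y\}$ is a lattice in $\fa$. We define its \emph{size} $\ell(y)$ to be the least $L$ for which there are $r$ linearly independent periods of norm at most $L$. Up to constants, this is the diameter of the flat torus $Ay$.

In rank one, an orbit segment of length $R$ can be followed by a closed orbit of length $O(R)$. The usual proof produces a single element of $\Gamma$. In higher rank it therefore controls one period and says nothing about the other $r-1$. We ask whether all $r$ periods can be made $O(R)$. If so, the prescribed piece fills a fixed proportion of the compact orbit, and this is the link with Problem~\ref{prob:equi}.

\subsection{Structure of the paper and results}
By the arithmeticity theorem, $\Gamma$ comes from an algebraic group over a number field. We say that $\Gamma$ is of \emph{inner type} if that group is an inner form of a split group. The cocompact lattices of inner type in $\SL_n(\bR)$ are, up to commensurability, the ones described above. If $G$ has type $B_r$, $C_r$, $G_2$, $F_4$, $E_7$ or $E_8$, then every lattice is of inner type.

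In \S\ref{sec:prelim} we fix notation and reduce the closing problem to an arithmetic one: the congruence subgroup of level $N$ should contain a lattice in a conjugate of $A$, with generators of size $O(\log N)$. In \S\ref{sec:csa} we find such lattices in central simple algebras over $\bQ$, and in \S\ref{sec:general} we pass to all inner forms. This proves our main result.

\begin{theorem}\label{thm:closing}
Let $\Gamma<G$ be a cocompact lattice of inner type. There is $C>0$ such that for every $x\in X$ and every $R\ge1$ there is a point $y\in X$ with compact $A$-orbit satisfying $\ell(y)\le CR$ and
\[
d(a(v)x,a(v)y)\le e^{-R}\qquad\text{for all }v\in\fa\text{ with }\|v\|\le R.
\]
\end{theorem}

Note that no recurrence is assumed of $x$. In \S\ref{sec:limits} we apply the theorem to a point whose orbit visits several prescribed places, and obtain the following.

\begin{theorem}\label{thm:limits}
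Let $\Gamma<G$ be a cocompact lattice of inner type. There is $c>0$ with the following property. Let $\nu_1,\nu_2,\dots$ be finitely or countably many ergodic $A$-invariant probability measures on $X$, and let $\lambda_i>0$ satisfy $\sum\lambda_i\le1$. Then some sequence of periodic measures converges in the weak$^*$ topology to a measure $\mu$ with
\[
\mu\ge c\sum_i\lambda_i^{r}\,\nu_i .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\Gamma<G$ be a cocompact lattice of inner type. There is a sequence of distinct compact $A$-orbits in $X$ whose measures converge to a limit which dominates a positive multiple of the Haar measure and gives positive mass to every compact $A$-orbit. In particular, the set of ergodic $A$-invariant probability measures is not closed, and both parts of Problem~\ref{prob:equi} have a negative answer.
\end{corollary}

Finally, in \S\ref{sec:optimal} we show that the linear bound in Theorem~\ref{thm:closing} is optimal for almost every $x$. We do not treat lattices of outer type, which exist in types $A_r$, $D_r$ and $E_6$.

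\subsection{Comparison with earlier results}
On the space of lattices $\SL_n(\bR)/\SL_n(\bZ)$, Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV1} showed that periodic measures can lose mass to the cusp, and Shapira \cite{Sh} showed that they can lose all of it. The work closest to ours is that of Solan and Yifrach \cite{SY}. On the same space, they approximate any piece of an orbit by a fixed proportion of a compact orbit, and they obtain limits having any countably many prescribed ergodic components. Theorems~\ref{thm:closing} and~\ref{thm:limits} are the counterparts of their results for compact quotients and for groups of every Dynkin type.

The plan of combining units which are congruent to one with Hecke operators is taken from \cite{SY}. The point to be settled on a compact quotient is the supply of tori. Every number field of degree $n$ embeds in $M_n(\bQ)$, but here the tori must embed in a given anisotropic group while keeping their units small.

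The known positive results concern large collections of orbits. The union of all compact orbits, suitably ordered and weighted, equidistributes \cite{DL}, and so do the packets attached to cubic orders on the space of lattices \cite{ELMV2}. On $X_D$ with $n$ prime, collections whose volume is at least a power of the discriminant have a Haar component in every limit \cite{ELMV1}; see also \cite{Kh}. It is conjectured in \cite{ELMV1} that single orbits of such volume have only algebraic limits. Corollary~\ref{cor:main} shows that this conjecture cannot be freed from a hypothesis on the volume, even on $X_D$.

\section{Preliminaries}\label{sec:prelim}
We collect here the facts about $A$-orbits and arithmetic groups that will be used. Our general reference for the latter is \cite{PR}. Implied constants may depend on $G$, $\Gamma$ and the auxiliary data fixed along the way.

Write $m_X$ for the Haar probability measure on $X$, $B(\rho)$ for the closed ball of radius $\rho$ about $0$ in $\fa$, and $|E|$ for the Lebesgue measure of $E\subset\fa$. We also use $d$ for the metric on $G$. Since this metric is right invariant, there is $\kappa>0$ such that
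\begin{equation}\label{eq:lip}
d(gx,x)\le d(g,1),\qquad d(a(v)x,a(v)y)\le e^{\kappa\|v\|}d(x,y)
\end{equation}
for all $g\in G$, $v\in\fa$ and $x,y\in X$.

The following lemma turns a bound on the size of an orbit into a lower bound for its measure.

\begin{lemma}\label{lem:mass}
Let $Ay$ be compact, let $f\ge0$ be continuous on $X$, and let $\rho>0$. Then
\[
\mu_{Ay}(f)\ge\frac1{|B(\rho+r\ell(y))|}\int_{B(\rho)}f(a(v)y)\,dv .
\]
\end{lemma}
\begin{proof}
Tile $\fa$ by the translates of the parallelepiped spanned by $r$ independent periods of norm at most $\ell(y)$. Each tile has diameter at most $r\ell(y)$, and the average of $f(a(v)y)$ over each tile is $\mu_{Ay}(f)$. The same is then true of the average over the union $W$ of the tiles meeting $B(\rho)$. It remains to note that $B(\rho)\subset W\subset B(\rho+r\ell(y))$.
\end{proof}

Choose a system of positive roots, and let $U^+$ and $U^-$ be the unipotent groups generated by the positive and the negative root groups.

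\begin{lemma}\label{lem:connect}
There is a compact set $\Omega\subset G$ such that for all $x,z\in X$ one can find $u^\pm\in U^\pm\cap\Omega$ and $a\in A\cap\Omega$ with $u^+x=u^-az$.
\end{lemma}
\begin{proof}
The product map $U^+\times U^-\times A\to G$ is an open embedding. Let $V$ be the image of a relatively compact open neighbourhood of the identity. Since $X$ is compact, every $U^+$-orbit in $X$ is dense \cite{Ve}. So for each pair $(x,z)$ there is $u\in U^+$ with $ux\in Vz$. The same $u$ works for all nearby pairs, and therefore finitely many elements $u$ suffice for all of $X\times X$. Writing $ux=u_1u^-az$ with $u_1u^-a\in V$, we take $u^+=u_1^{-1}u$.
\end{proof}

We turn to the arithmetic description of $\Gamma$. By Margulis' theorem \cite{Ma} there are a totally real field $F\subset\bR$ and a simply connected, absolutely almost simple $F$-group $\bG$ such that $\bG(\bR)=G$, the group $\bG$ is compact at the other real places of $F$, and $\Gamma$ is commensurable with $\bG(\cO_F)$. By definition, $\Gamma$ is of inner type if $\bG$ is the twist of a split group by a class in $H^1(F,\bG_0)$, where $\bG_0$ is the split adjoint group. In that case $\bG$ splits at all but finitely many places.

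For a semisimple $F$-group $\bH$ with a fixed embedding in some $\SL_q$, and an integer $N\ge1$, put
\[
\bH[N]=\bH(F)\cap\bigl(1+NM_q(\cO_F)\bigr).
\]
We fix such an embedding of $\bG$ and write $\Gamma_0=\bG[1]$.

The next lemma is a soft form of the equidistribution of Hecke points; see \cite{COU} for sharp versions. What matters for us is that $M$ does not depend on $g$.

\begin{lemma}\label{lem:hecke}
Assume that $\Gamma$ is of inner type. There is $C_0>0$ such that for every $0<\delta<\frac12$ there is an integer $M$, with $\delta^{-1}\le M\le\delta^{-C_0}$, having the following property. For all $g,h\in G$ there is $\gamma\in\bG(F)$ such that
\[
d(g\gamma,h)<\delta\qquad\text{and}\qquad\gamma,\gamma^{-1}\in M^{-1}M_q(\cO_F).
\]
\end{lemma}
\begin{proof}
Fix a finite place $\fp$ at which $\bG$ splits, lying over the rational prime $p$. Let $G_\fp=\bG(F_\fp)$, let $K_\fp$ be its subgroup of integral matrices, and let $\Gamma_\fp$ consist of the elements of $\bG(F)$ which are integral at all finite places other than $\fp$. Then $\Gamma_\fp$ is a lattice in $G\times G_\fp$. By strong approximation \cite[Ch.~7]{PR} its projections to both factors are dense. Put $Y=(G\times G_\fp)/\Gamma_\fp$, with its invariant probability measure. Density in $G_\fp$ identifies $K_\fp\backslash Y$ with $G/\Gamma_0$. Density in $G$ shows that $G_\fp$ has no nonzero invariant vector in the space $L^2_0(Y)$ of functions of mean zero.

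The group $G_\fp$ has property (T), because its rank is $r\ge2$. Let $Q\supset K_\fp$ be a symmetric compact open set generating $G_\fp$, and let $P$ be the operator of averaging over $Q$. Then the norm $\beta$ of $P$ on $L_0^2(Y)$ is less than $1$; see \cite[\S1.6 and Appendix G]{BHV}. Fix $s\ge1$ such that $p^sQ$ consists of integral matrices.

Let $E,E'\subset Y$ be the preimages of the open balls of radius $\delta/2$ about $g\Gamma_0$ and $h\Gamma_0$. Since $G/\Gamma_0$ is compact, both have measure at least $c_0\delta^{\dim G}$, with $c_0>0$ independent of $g$ and $h$. Hence
\[
\langle P^k1_E,1_{E'}\rangle\ge c_0^2\delta^{2\dim G}-\beta^k .
\]
Let $k$ be the least positive integer for which the right side is positive and $p^{sk}\ge\delta^{-1}$, and put $M=p^{sk}$. Then $k\ll\log(1/\delta)$, so $M\le\delta^{-C_0}$ for a suitable $C_0$.

Positivity gives $b\in Q^k$ with $bE\cap E'\ne\varnothing$. This means that
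\[
(g'\gamma,\;bk_1\gamma)=(h',k_2)
\]
for some $\gamma\in\Gamma_\fp$, some $k_1,k_2\in K_\fp$, and some $g',h'\in G$ at distance less than $\delta/2$ from $g,h$ respectively. The first coordinate and right invariance give $d(g\gamma,h)<\delta$. The second gives $\gamma=k_1^{-1}b^{-1}k_2$, so $M\gamma$ and $M\gamma^{-1}$ are integral at $\fp$. They are integral at the other finite places because $\gamma\in\Gamma_\fp$.
\end{proof}

We can now isolate the arithmetic property on which everything rests.

\begin{definition}\label{def:short}
Let $\bH$ be a semisimple $F$-group which splits over $\bR$, and let $\fa_H$ be the Lie algebra of a maximal split torus of $\bH(\bR)$, equipped with a norm. We say that $\bH$ \emph{has short tori} if for every large enough integer $N$ there are $g\in\bH(\bR)$ and a basis $(v_i)$ of $\fa_H$ such that
\[
\|v_i\|\ll\log N\qquad\text{and}\qquad g^{-1}\exp(v_i)g\in\bH[N]\qquad\text{for all }i.
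\]
\end{definition}

A product of groups with short tori clearly has short tori. The following lemma shows, among other things, that the property does not depend on the matrix embedding.

\begin{lemma}\label{lem:transfer}
Let $\phi:\bH\to\bH'$ be an $F$-homomorphism with finite kernel between semisimple groups of the same rank, both split over $\bR$. If $\bH$ has short tori then so does $\bH'$.
\end{lemma}
\begin{proof}
The entries of $\phi(h)-1$ are polynomials over $F$, without constant term, in the entries of $h-1$. If the integer $e$ is a common denominator of their coefficients, then $\phi(\bH[eN])\subset\bH'[N]$ for all $N$. Moreover, $d\phi$ maps $\fa_H$ isomorphically onto a conjugate of $\fa_{H'}$. It now suffices to apply $\phi$ to the data given by Definition~\ref{def:short} at level $eN$.
\end{proof}

\begin{theorem}\label{thm:criterion}
If $\Gamma$ is of inner type and $\bG$ has short tori, then the conclusion of Theorem~\ref{thm:closing} holds.
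\end{theorem}
\begin{proof}
After enlarging $C$, we may assume that $R$ exceeds any fixed constant. Write $x=h\Gamma$, put $\delta=e^{-(\kappa+1)R}$, and let $M$ be given by Lemma~\ref{lem:hecke}. Definition~\ref{def:short} with $N=M^2$ provides $g\in G$ and a basis $v_1,\dots,v_r$ of $\fa$ such that
\[
\|v_i\|\ll\log M\ll R,\qquad\gamma_i:=g^{-1}a(v_i)g\in\bG[M^2].
\]
Now let $\gamma$ be the element given by Lemma~\ref{lem:hecke} for the pair $g,h$, and put $y=g\gamma\Gamma$. Then $d(x,y)<\delta$, and \eqref{eq:lip} gives $d(a(v)x,a(v)y)\le e^{-R}$ for $\|v\|\le R$.

The matrix
\[
\gamma^{-1}\gamma_i\gamma=1+(M\gamma^{-1})\,\frac{\gamma_i-1}{M^2}\,(M\gamma)
\]
is integral, so it lies in $\Gamma_0$. By commensurability there is a fixed integer $I\ge1$ such that the $I$-th power of every element of $\Gamma_0$ lies in $\Gamma$. Therefore
\[
a(Iv_i)y=g\gamma\,(\gamma^{-1}\gamma_i\gamma)^I\,\Gamma=y .
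\]
Thus $Ay$ is compact and $\ell(y)\le I\max_i\|v_i\|\ll R$.
\end{proof}

For groups other than $\SL_n$ we shall need three facts from Galois cohomology. The first two are due to Kneser, Harder and Chernousov, see \cite[Ch.~6]{PR}. The third is a special case of the description of $H^1$ as a fibre product given by Sansuc and Borovoi, see \cite[\S5]{Bo}.

\begin{theorem}\label{thm:coh}
Let $\bH$ be a connected semisimple group over a field $k$, and let $Z_{\bH}$ be the kernel of its simply connected covering. Let $\partial:H^1(k,\bH)\to H^2(k,Z_{\bH})$ be the connecting map.
\begin{enumerate}
\item If $k$ is a $p$-adic field, then $\partial$ is bijective.
\item If $k$ is a number field and $\bH$ is adjoint, then a class in $H^1(k,\bH)$ which is trivial at every place is trivial.
\item If $k=\bQ$, then $\partial$ restricts to a bijection from the classes in $H^1(\bQ,\bH)$ which are trivial over $\bR$ onto the classes in $H^2(\bQ,Z_{\bH})$ which are trivial over $\bR$.
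\end{enumerate}
\end{theorem}

\section{Construction of compact orbits}
\subsection{Explicit units in central simple algebras}\label{sec:csa}
The classical source of totally real fields with small units is the family
\[
(x-a_1)\cdots(x-a_n)-1
\]
of Ankeny, Brauer and Chowla \cite{ABC}, in which each $\theta-a_i$ is a unit for a root $\theta$. To embed such a field in a given algebra we must control it at the primes where the algebra ramifies. We do this by replacing the constant $1$ with the product $b$ of those primes, and by taking all the $a_i$ divisible by $b$. The polynomial then becomes Eisenstein at each of these primes. The numbers $\theta-a_i$ are no longer units, but the numbers $(\theta-a_i)^n/b$ are. Units of this form go back to Bernstein and Hasse \cite{BH}.

\begin{lemma}\label{lem:units}
Fix $n\ge2$ and a squarefree integer $b>1$. For an integer $N\ge1$ put $t=bN$ and
\[
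f_N(x)=(x-t)(x-2t)\cdots(x-nt)-b .
\]
Let $\theta$ be a root of $f_N$ and put $\epsilon_i=(\theta-it)^n/b$ for $1\le i\le n$.
\begin{enumerate}
\item The polynomial $f_N$ is irreducible over $\bQ_p$ for every prime $p\mid b$.
\item Each $\epsilon_i$ lies in $1+N\bZ[\theta]$ and has norm $\pm1$.
\item For large $N$ the field $\bQ(\theta)$ is totally real, and its embeddings $\sigma_1,\dots,\sigma_n$ can be numbered so that
\[
\bigl(\log|\sigma_j(\epsilon_i)|\bigr)_{j=1}^n=n\log t\cdot(\mathbf 1-ne_i)+O(1).
\]
Here $\mathbf 1=(1,\dots,1)$, and $e_1,\dots,e_n$ is the standard basis of $\bR^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $p\mid t$ we have $f_N\equiv x^n$ modulo $p$. Since $n\ge2$ we have $f_N(0)\equiv-b\not\equiv0$ modulo $p^2$. So $f_N$ is Eisenstein at $p$.

(2) The numbers $\theta-it$ are all congruent modulo $t\bZ[\theta]$, and their product is $b$. Hence $(\theta-it)^n\in b+t\bZ[\theta]$, that is, $\epsilon_i\in1+N\bZ[\theta]$. The norm of $\theta-it$ is $(-1)^nf_N(it)=\pm b$, so the norm of $\epsilon_i$ is $\pm1$.

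(3) For $t>1$, the values of $\prod_i(x-it)$ at $x=jt-1$ and at $x=jt+1$ have opposite signs and absolute value at least $(t-1)^{n-1}$. Once this exceeds $b$, the polynomial $f_N$ has a root $\theta_j\in(jt-1,jt+1)$ for each $1\le j\le n$. Let $\sigma_j(\theta)=\theta_j$. For $i\ne j$ we have $\log|\theta_j-it|=\log t+O(1)$. The relation $\prod_i(\theta_j-it)=b$ then gives $\log|\theta_j-jt|=-(n-1)\log t+O(1)$. The formula follows.
\end{proof}

For a central simple algebra $D$ we write $\SL_1(D)$ for the algebraic group of elements of reduced norm one.

\begin{theorem}\label{thm:csa}
Let $D$ be a central simple algebra of degree $n\ge2$ over $\bQ$ with $D\otimes\bR\simeq M_n(\bR)$. Then $\SL_1(D)$ has short tori.
\end{theorem}
\begin{proof}
Fix a maximal order $\cO\subset D$. Realize $\bH=\SL_1(D)$ as a matrix group through left multiplication on $\cO$. Then $\bH[N]$ consists of the elements of $1+N\cO$ of reduced norm one.

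Choose a squarefree $b>1$ divisible by every prime at which $D$ ramifies, and let $K=\bQ(\theta)$ be the field of Lemma~\ref{lem:units}, with $N$ large. At each prime $p\mid b$ the algebra $K\otimes\bQ_p$ is a field of degree $n$, so it splits $D$. At all the other places $D$ is already split. By the Albert--Brauer--Hasse--Noether theorem $K$ splits $D$, and since $[K:\bQ]=n$, it embeds in $D$ \cite[\S\S28, 32]{Re}. The ring $\bZ[\theta]$ lies in some maximal order. Since $D$ splits over $\bR$ and $\bQ$ has class number one, Eichler's theorem shows that all maximal orders are conjugate \cite[\S\S34, 35]{Re}. We may therefore assume that $\theta\in\cO$.

The reduced characteristic polynomial of $\theta$ is $f_N$, and the reduced norm restricts on $K$ to the field norm. By Lemma~\ref{lem:units}(2) we get $\epsilon_i^2\in\bH[N]$. Since $f_N$ has distinct real roots, there is $g\in\SL_n(\bR)$ with $g\theta g^{-1}=\operatorname{diag}(\sigma_1(\theta),\dots,\sigma_n(\theta))$. Then $g\epsilon_i^2g^{-1}=\exp(v_i)$, where
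\[
v_i=2n\log t\cdot(\mathbf 1-ne_i)+O(1).
\]
The vectors $\mathbf 1-ne_i$ with $1\le i\le n-1$ form a basis of the hyperplane of sum zero. For large $N$ the same is true of $v_1,\dots,v_{n-1}$, and $\|v_i\|\ll\log N$.
\end{proof}

Together with Theorem~\ref{thm:criterion}, this already proves Theorem~\ref{thm:closing} for the spaces $X_D$.

\begin{example}
Let $E$ be the cubic subfield of $\bQ(\zeta_7)$, let $\sigma$ generate its Galois group, and let $D$ be the cyclic algebra $(E/\bQ,\sigma,2)$. It is a division algebra ramified exactly at $2$ and $7$. For this $D$, the compact orbits of Theorem~\ref{thm:closing} may all be taken from the cubic fields defined by
\[
(x-14N)(x-28N)(x-42N)-14 .
\]
\end{example}

\subsection{The other inner forms}\label{sec:general}
We reduce the general case to groups of type $A$ by finding a subgroup of full rank. When $F\ne\bQ$ only factors of rank one will occur, and for these no explicit units are needed.

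\begin{lemma}\label{lem:quat}
Let $D$ be a quaternion algebra over $F$ which splits at the given embedding $F\subset\bR$ and ramifies at the other real places. Then $\bH=\SL_1(D)$ has short tori.
\end{lemma}
\begin{proof}
The group $\bH[1]$ is a lattice in $\SL_2(\bR)$. It therefore contains a free group on two generators whose nontrivial elements are all hyperbolic. The index of $\bH[N]$ in $\bH[1]$ is at most a fixed power of $N$. Hence, for some $L\ll\log N$, two of the $2^L$ positive words of length $L$ lie in the same coset. Their quotient is a hyperbolic element $h\in\bH[N]$ of word length at most $2L$. Then $h^2$ is conjugate in $\SL_2(\bR)$ to $\operatorname{diag}(e^s,e^{-s})$ with $0<s\ll\log N$.
\end{proof}

The torus used in the first half of the next proof goes back to Weisfeiler (see \cite[Ch.~6]{PR}). Strongly orthogonal roots were used to produce small flat tori in congruence covers by Belolipetsky and Weinberger \cite{BW}.

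\begin{lemma}\label{lem:subgroup}
Assume that $\Gamma$ is of inner type. There is an $F$-homomorphism with finite kernel
\[
\SL_1(D_1)\times\dots\times\SL_1(D_k)\longrightarrow\bG
\]
whose source has rank $r$ and splits over $\bR$, where the $D_i$ are central simple algebras over $F$. Moreover, either $F=\bQ$, or all the $D_i$ are quaternion algebras as in Lemma~\ref{lem:quat}.
\end{lemma}
\begin{proof}
Let $\xi\in H^1(F,\bG_0)$ be a class defining $\bG$. Since the diagram automorphisms of $\bG_0$ are defined over $F$, the group $\bG$ splits over an extension of $F$ exactly when $\xi$ becomes trivial there. Let $W$ be the Weyl group.

\emph{Suppose first that $-1\in W$.} Then the type is $B_r$, $C_r$, $D_r$ with $r$ even, $G_2$, $F_4$, $E_7$ or $E_8$, and $Z_{\bG_0}$ is a product of at most two copies of $\mu_2$. Let $S$ be a nonempty finite set of finite places containing all those at which $\bG$ is not split. By weak approximation there is $\Delta\in F$ which is positive at the given embedding, negative at the other real places, and a non-square at every place of $S$. Put $K=F(\sqrt\Delta)\subset\bR$.

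A quadratic extension of a $p$-adic field kills the $2$-torsion of its Brauer group. By Theorem~\ref{thm:coh}(1), the class $\xi$ is therefore trivial at every finite place of $K$. It is trivial at the two real places of $K$ because $G$ is split. By Theorem~\ref{thm:coh}(2), $\bG$ splits over $K$.

Let $\tau$ be the nontrivial automorphism of $K/F$. The Weil restriction to $F$ of the variety of Borel subgroups of $\bG_K$ is rational, so its $F$-points are Zariski dense. Being opposite is a nonempty open condition on a pair of Borel subgroups. Hence there is a Borel $K$-subgroup $\mathbf B$ which is opposite to $\tau\mathbf B$. The intersection $\mathbf T=\mathbf B\cap\tau\mathbf B$ is a maximal torus, defined over $F$ and split over $K$. Since $\bG$ is an inner form, $\tau$ acts on the roots of $\mathbf T$ as an element of $W$. This element exchanges the positive and the negative roots, so it equals $-1$.

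It follows that for every root $\alpha$ the subgroup $\bG_\alpha$ generated by the root groups of $\pm\alpha$ is defined over $F$. As $\bG$ is simply connected, $\bG_\alpha$ is a form of $\SL_2$. Thus $\bG_\alpha=\SL_1(D_\alpha)$ for a quaternion algebra $D_\alpha$. This algebra splits over $K\subset\bR$, and it ramifies at the other real places of $F$ because $\bG$ is compact there. Each of the root systems listed above contains $r$ roots which are pairwise strongly orthogonal, meaning that neither the sum nor the difference of two of them is a root or zero. The corresponding groups $\bG_\alpha$ commute, and their product gives the required homomorphism.

\emph{Suppose now that $-1\notin W$.} Then the type is $A_r$, $D_r$ with $r\ge5$ odd, or $E_6$. The compact real forms of these types are outer forms, so $F=\bQ$. In type $A_r$ the group $\bG$ is itself of the form $\SL_1(D)$, and there is nothing to prove.

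In type $D_r$ put $e=4$, and take the closed subsystem $A_3+(r-3)A_1$ formed by the roots $\pm e_i\pm e_j$ with $i,j$ in the same one of the blocks $\{1,2,3\},\{4,5\},\dots,\{r-1,r\}$. In type $E_6$ put $e=3$, and take the closed subsystem $3A_2$. Let $\bH_0\subset\bG_0$ be the corresponding split semisimple subgroup. It has rank $r$, and its simply connected cover is a product of groups $\SL_{n_i}$ with $n_i\mid e$.

The inclusion $\bH_0\subset\bG_0$ lifts to the simply connected covers. The image of the lift contains a maximal torus, and hence the centre. We thus obtain a surjection
\[
Z_{\bH_0}\longrightarrow Z_{\bG_0}\simeq\mu_e
\]
of diagonalizable groups killed by $e$. On characters it is an embedding of $\bZ/e\bZ$ in a finite abelian group killed by $e$, and such an embedding splits. So the surjection has a section over $\bQ$.

The class $\xi$ is trivial over $\bR$. Using the section, we lift $\partial\xi$ to a class in $H^2(\bQ,Z_{\bH_0})$ which is trivial over $\bR$. By Theorem~\ref{thm:coh}(3) for $\bH_0$, this lift equals $\partial\zeta$ for some $\zeta\in H^1(\bQ,\bH_0)$ which is trivial over $\bR$. By the same statement for $\bG_0$, the image of $\zeta$ in $H^1(\bQ,\bG_0)$ is $\xi$. Twisting the map of simply connected covers by $\zeta$ now gives a homomorphism with finite kernel into $\bG$. Its source is an inner twist of $\prod\SL_{n_i}$ which is trivial over $\bR$, that is, a product of groups $\SL_1(D_i)$ with each $D_i$ split over $\bR$.
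\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
Each factor in Lemma~\ref{lem:subgroup} has short tori, by Theorem~\ref{thm:csa} or by Lemma~\ref{lem:quat}. Hence so does their product, and by Lemma~\ref{lem:transfer} so does $\bG$. Now apply Theorem~\ref{thm:criterion}.
\end{proof}

\subsection{Limits of periodic measures}\label{sec:limits}
We first string together generic pieces for the measures $\nu_i$ along one regular direction in $\fa$, as in Bowen's specification argument. We then close up the resulting orbit.

\begin{proof}[Proof of Theorem~\ref{thm:limits}]
Fix $w\in\fa$ with $\alpha(w)\ge1$ for every positive root $\alpha$. Fix $\eta>0$ such that $|\alpha(v)|\le\frac12$ for all roots $\alpha$ and all $v\in B(\eta)$. With $C$ as in Theorem~\ref{thm:closing}, put
\[
\rho=2\|w\|+\eta,\qquad c=\Bigl(\frac{\eta}{\rho(1+rC)}\Bigr)^r .
\]
We begin with finitely many measures $\nu_1,\dots,\nu_k$. By the pointwise ergodic theorem for $\bR^r$-actions there are points $z_i\in X$ such that
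\begin{equation}\label{eq:generic}
\lim_{L\to\infty}\frac1{|B(L)|}\int_{B(L)}f(a(v)z_i)\,dv=\nu_i(f)\qquad\text{for all }f\in C(X).
\end{equation}

Let $R$ be large. Put $T_0=0$ and, for $1\le i\le k$,
\[
S_i=T_{i-1}+\lambda_iR,\qquad T_i=T_{i-1}+2\lambda_iR,\qquad B_i=S_iw+B(\eta\lambda_iR).
\]
The balls $B_i$ lie in $B(\rho R)$. They are pairwise disjoint, because for a positive root $\alpha$ the function $\alpha/\alpha(w)$ maps $B_i$ into the open interval $(T_{i-1},T_i)$.

Starting from any $x_0\in X$, we define $x_1,\dots,x_k$ inductively. Lemma~\ref{lem:connect} gives $u_i^\pm\in U^\pm\cap\Omega$ and $a_i\in A\cap\Omega$ with
\[
u_i^+a(T_{i-1}w)x_{i-1}=u_i^-a_i\,a(-\lambda_iRw)z_i ,
\]
and we set
\[
x_i=a(-T_{i-1}w)\,u_i^+\,a(T_{i-1}w)\,x_{i-1}.
\]

Fix $i$ and $v\in B(\eta\lambda_iR)$, and write $v'=S_iw+v\in B_i$. On the one hand,
\[
a(v')x_i=\bigl[a(\lambda_iRw+v)\,u_i^-\,a(\lambda_iRw+v)^{-1}\bigr]\,a(v)a_iz_i .
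\]
Every positive root is at least $\lambda_iR/2$ at $\lambda_iRw+v$. So the element in brackets is within $O(e^{-\lambda_iR/2})$ of the identity. On the other hand, for $j>i$,
\[
a(v')x_j=\bigl[a(v'-T_{j-1}w)\,u_j^+\,a(v'-T_{j-1}w)^{-1}\bigr]\,a(v')x_{j-1}.
\]
Since $T_{j-1}\ge S_i+\lambda_iR$, every positive root is at most $-\lambda_iR/2$ at $v'-T_{j-1}w$. So this bracket too is within $O(e^{-\lambda_iR/2})$ of the identity. By \eqref{eq:lip} we conclude that
\[
d\bigl(a(v')x_k,\;a(v)a_iz_i\bigr)\ll ke^{-\lambda_iR/2}.
\]

Apply Theorem~\ref{thm:closing} to the point $x_k$ and the radius $\rho R$. We obtain a compact orbit $Ay_R$ with $\ell(y_R)\le C\rho R$ such that, for each $i$,
\begin{equation}\label{eq:shadow}
\sup_{v\in B(\eta\lambda_iR)}d\bigl(a(S_iw+v)y_R,\;a(v)a_iz_i\bigr)\longrightarrow0\qquad(R\to\infty).
\end{equation}
Let $f\ge0$ be continuous. The elements $a_i$ depend on $R$ but stay bounded, so replacing $z_i$ by $a_iz_i$ does not affect the limit \eqref{eq:generic}. By \eqref{eq:shadow} and uniform continuity, the average of $f(a(v')y_R)$ over $v'\in B_i$ therefore tends to $\nu_i(f)$. Since the $B_i$ are disjoint, Lemma~\ref{lem:mass} gives
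\[
\mu_{Ay_R}(f)\ge\frac1{|B(\rho(1+rC)R)|}\sum_{i=1}^k\int_{B_i}f(a(v')y_R)\,dv'
=c\sum_{i=1}^k\lambda_i^r\nu_i(f)+o(1).
\]
Thus any limit point $\mu^{(k)}$ of the measures $\mu_{Ay_R}$, as $R\to\infty$, satisfies $\mu^{(k)}\ge c\sum_{i\le k}\lambda_i^r\nu_i$.

For an infinite family, let $\mu$ be a limit point of the measures $\mu^{(k)}$ as $k\to\infty$. It dominates every partial sum of $c\sum\lambda_i^r\nu_i$, and hence the whole sum. It also lies in the closure of the set of periodic measures, which is compact and metrizable. So it is the limit of a sequence of periodic measures.
\end{proof}

For the corollary, and again in \S\ref{sec:optimal}, we need a crude count of the compact orbits.

\begin{lemma}\label{lem:count}
There is $C_1>0$ such that for every $L\ge1$ the number of compact $A$-orbits of size at most $L$ is at most $e^{C_1L}$.
\end{lemma}
\begin{proof}
Write such an orbit as $Ag\Gamma$, with $g$ in a fixed compact subset of $G$, and let $v_1,\dots,v_r$ be independent periods of norm at most $L$. The elements $\gamma_i=g^{-1}a(v_i)g$ lie in $\Gamma$ and are within distance $O(L)$ of the identity. Since $\Gamma$ is discrete and the volume of balls in $G$ grows at most exponentially, there are $e^{O(L)}$ possibilities for the tuple $(\gamma_i)$. Since $G$ is split, the identity component of the centralizer of this tuple is $g^{-1}Ag$. So the tuple determines $g$ up to left multiplication by the normalizer of $A$, in which $A$ has finite index.
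\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The measure $m_X$ is $A$-ergodic by Moore's theorem. Periodic measures are ergodic, and there are countably many of them by Lemma~\ref{lem:count}. Apply Theorem~\ref{thm:limits}, with $\lambda_i=2^{-i}$, to a list consisting of $m_X$ and all the periodic measures. The limit gives positive mass to a compact orbit and to its complement, so it is not ergodic. In particular it is not periodic, and we may pass to a subsequence in which the orbits are distinct.
\end{proof}

\subsection{Optimality of the rate}\label{sec:optimal}
The same count shows that a typical piece of orbit cannot be closed more cheaply than in Theorem~\ref{thm:closing}.

\begin{theorem}
There is $c_1>0$ such that the following holds for $m_X$-almost every $x$. For all large $R$, every compact orbit $Ay$ with $d(x,y)\le e^{-R}$ satisfies $\ell(y)>c_1R$.
\end{theorem}
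\begin{proof}
A compact orbit of size at most $L$ is the image of $B(rL)$ under the $1$-Lipschitz map $v\mapsto a(v)y$. For $L,k\ge1$ it is therefore covered by $O(L^re^{rk})$ balls of radius $e^{-k}$. Since $\dim G>r$, its closed $e^{-k}$-neighbourhood has measure $O(L^re^{-k})$.

Put $c_1=1/(2C_1)$. For a large integer $k$, let $E_k$ be the set of points within distance $e^{-k}$ of a compact orbit of size at most $c_1(k+1)$. By Lemma~\ref{lem:count} we have $m_X(E_k)\ll k^re^{-k/2}$. By the Borel--Cantelli lemma, almost every $x$ lies in only finitely many $E_k$. Taking $k=\lfloor R\rfloor$ gives the claim.
\end{proof}

We end with two questions that our method leaves open. The second is the analogue for $X_D$ of a question raised in \cite{SY}.

\begin{problem}
Does Theorem~\ref{thm:closing} hold for lattices of outer type, for instance for those attached to division algebras with an involution of the second kind?
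\end{problem}

\begin{problem}
Let $n\ge3$ be prime. Can a periodic measure on $X_D$ be the limit of other periodic measures?
\end{problem}

\end{document}
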